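\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{specialtheorem}{Theorem}
\renewcommand{\thespecialtheorem}{\Alph{specialtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\Id}{\mathrm{Id}}
\begin{document}

\title{Static Vacuum Black Holes of Finite Mass without Axial Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
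\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

In this paper we construct complete, smooth solutions of the static vacuum Einstein equations
\begin{equation}\label{static}
u\Ric_g=D^2u,\qquad \Delta_g u=0
\end{equation}
which have infinitely many black holes, finite total mass, bounded potential, and no continuous spatial symmetry.

Call $(M,g,u)$ a \emph{black hole solution} if $(M,g)$ is a connected, metrically complete Riemannian 3-manifold with non-empty boundary, $g$ and $u$ are smooth up to $\partial M$ and solve \eqref{static}, and $u$ is positive in the interior and zero on $\partial M$. Thus no struts, strings or other singularities are allowed. The boundary is the \emph{horizon}. The \emph{mass} of a compact component $\Sigma$ of the horizon is $\frac1{4\pi}\int_\Sigma|\nabla u|$.

By the theorem of Israel, Robinson and Bunting--Masood-ul-Alam \cite{I,Ro,BM}, an asymptotically flat black hole solution is a Schwarzschild metric. Anderson \cite{An1} showed that solutions of \eqref{static} model the degenerations of Yamabe metrics on 3-manifolds. The solutions which arise there are blow-up limits, so nothing is known in advance about their asymptotics or the size of their horizons. One would like to deduce asymptotic flatness from the equations, since the large spheres in an asymptotically flat end are what relate a degeneration to topology. This raises the problem of describing black hole solutions without assumptions at infinity.

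When the horizon is compact, much is known. Following work of Anderson \cite{An2}, Reiris \cite{Re} proved that such a solution is Schwarzschild, or flat, or has the topology and Kasner asymptotics of the periodic solutions of Myers and Korotkin--Nicolai \cite{My,KN}. In particular it is Schwarzschild if $u$ is bounded. The periodic solutions themselves have infinitely many black holes, but their mass is infinite, their Newtonian potential diverges and has to be renormalized, and $u$ is unbounded. Anderson conjectured that no smooth solution is obtained by superposing infinitely many Schwarzschild black holes with convergent potential \cite[\S1.3]{An1}; the question is raised again in \cite[\S2]{An2}. Moreover, to our knowledge, every black hole solution found so far is locally a Weyl solution, that is, it has a Killing field preserving $u$.

Our main result is that both uniqueness and symmetry fail for non-compact horizons, even arbitrarily near the Schwarzschild metric.

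\begin{specialtheorem}\label{A}
For every sufficiently small $\eps>0$ there is a black hole solution $(M,g,u)$ with the following properties.

{\rm(i)} $M$ is homeomorphic to the complement in $\R^3$ of an infinite, locally finite family of disjoint open balls, centered on the three coordinate axes.

{\rm(ii)} The potential $u$ is bounded. One component $\Sigma_0$ of the horizon has mass $1+O(\eps)$. All the other components together have mass $O(\eps)$ and area $O(\eps)$.

{\rm(iii)} No open subset of $M$ carries a non-zero Killing field which preserves $u$.

{\rm(iv)} Outside any conical neighborhood of the axes, $u$ tends to $1$ at infinity and $g$ is asymptotic to a flat cone. This cone has angle $2\pi e^{-s}<2\pi$ along six rays, where $s=\eps^3(1+O(\eps))$.

{\rm(v)} As $\eps\to0$ the solutions, based at $\Sigma_0$, converge smoothly on compact sets to the Schwarzschild solution of mass $1$.
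\end{specialtheorem}

The conjecture of \cite{An1} was made for Weyl solutions. It fails in that class too, and there the masses can be prescribed and need not be small.

\begin{specialtheorem}\label{B}
Let $(m_j)_{j\in\mathbb Z}$ be positive numbers such that $m_j$ and $m_{-j}$ are non-increasing for large $j$, and
\begin{equation}\label{masses}
\sum_j m_j<\infty,\qquad \sum_{j\ge2}m_j\sqrt{\log j}=\sum_{j\ge2}m_{-j}\sqrt{\log j}=\infty .
\end{equation}
Then for each $F>0$ there is an axially symmetric black hole solution whose horizon consists of spheres of masses $m_j$. The function $\log u$ is the Newtonian potential of a finite measure, so $u<1$. Far from the axis the metric is asymptotic to a flat cone of angle $2\pi e^{-F}$.
\end{specialtheorem}

Both results rest on the following observation. A row of black holes is in equilibrium when the total attraction across each gap is the same number $F$. If $n$ equal masses are spread evenly with linear density $\mu$, the attraction across the middle gap is of order $\mu^2\log n$. Hence $F$ can be kept fixed while the density tends to zero, by dividing the mass more and more finely. Such a row can reach infinity with finite mass. From a distance it looks like a cosmic string, although it is a smooth vacuum solution.

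For Theorem \ref{A} we hang six such rows around a central black hole. Singular solutions with polyhedral arrangements of true cosmic strings appear in \cite{DC,FF}. Small static black holes have recently been glued along one axis into backgrounds with positive cosmological constant by LeFloch--Rozoy \cite{LR} and McCormick \cite{Mc}; see also \cite{Oz} for solutions with many horizons in that setting. As in \cite{Mc}, we balance the holes by Brouwer's theorem. The main difficulty here is that all estimates must be independent of the number of holes, while their spacing tends to zero and their joint potential is not small. We use the exact Weyl metric near each row, and we correct it in a norm which controls the gradient of the change in $\log u$. The force on each hole then changes by a small multiple of its mass, and these changes can be summed.

The paper is organized as follows. After background material in \S1, we prove Theorem \ref{B} in \S2. Approximate solutions are estimated in \S3 and corrected in \S4, and Theorem \ref{A} is proved in \S5. The linear analysis on the Schwarzschild metric is in the Appendix.

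\section{Background Material}

\subsection{}
Write $u=e^U$, $g=e^{-2U}\gamma$ and $G=e^{2U}d\tau^2+e^{-2U}\gamma$. The equations \eqref{static} say that $G$ is Ricci-flat, and
\begin{equation}\label{ricG}
\Ric_G=\Ric_\gamma-2\,dU^2+(\Delta_\gamma U)(\gamma-e^{4U}d\tau^2).
\end{equation}
A tensor is \emph{static} if it is invariant under translations and reflections of $\tau$. All tensors on 4-manifolds below are static. The Euclidean metrics are $g_E$ and $G_E=d\tau^2+g_E$, and $\Delta$ is the Euclidean Laplacian.

For a symmetric 2-tensor $k$ let $\bar k=k-\frac12(\tr k)G$ and $\beta k=-\dv\bar k$, and let $\delta^*W=\frac12\cL_WG$. At a Ricci-flat metric, the linearized Ricci curvature and the Lichnerowicz Laplacian satisfy
\begin{equation}\label{lin}
\Ric'k=\tfrac12\Delta_Lk-\delta^*\beta k,\qquad \beta\Delta_L=\nabla^*\nabla\beta,\qquad 2\beta\delta^*=\nabla^*\nabla .
\end{equation}

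Let $(\rho,z,\phi)$ be cylindrical coordinates on $\R^3$. For a function $\Xi(\rho,z)$ put
\[
\gamma[\Xi]=e^{2\Xi}(d\rho^2+dz^2)+\rho^2d\phi^2 .
\]
If $\Xi=c$ on a segment of the axis, this metric has cone angle $2\pi e^{-c}$ there. Its Ricci curvature $\cR(\Xi)$ is linear in $\Xi$:
\begin{gather}
\cR(\Xi)=-(\Xi_{\rho\rho}+\Xi_{zz})(d\rho^2+dz^2)+\rho^{-1}\big(\Xi_\rho(d\rho^2-dz^2)+2\Xi_z\,d\rho\,dz\big),\label{R}\\
\Delta_{\gamma[\Xi]}f=e^{-2\Xi}\Delta f+(1-e^{-2\Xi})\rho^{-2}f_{\phi\phi}.\label{lap}
\end{gather}
If $\nu(\rho,z)$ is harmonic and
\begin{equation}\label{weyl}
\lambda_\rho=\rho(\nu_\rho^2-\nu_z^2),\qquad \lambda_z=2\rho\nu_\rho\nu_z,
\end{equation}
then $\cR(\lambda)=2\,d\nu^2$. So $U=\nu$, $\gamma=\gamma[\lambda+\mathrm{const}]$ solves \eqref{static}. These are the Weyl solutions.

\subsection{}
A \emph{chain} is an increasing, locally finite sequence of disjoint intervals $I_j=[z_j-m_j,z_j+m_j]$ on the $z$-axis, with $\sum m_j<\infty$. We call $I_j$ a rod of mass $m_j$, and the interval between $I_j$ and $I_{j+1}$ the $j$-th gap. Let $\mu$ be one half of Lebesgue measure on the rods, and set
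\begin{equation}\label{nulambda}
\nu(x)=-\int\frac{d\mu(\zeta)}{|x-\zeta|},\qquad
\lambda(x)=-\iint\frac{1-\cos\angle}{(\zeta-\zeta')^2}\,d\mu(\zeta)\,d\mu(\zeta'),
\end{equation}
where $\angle$ is the angle at $x$ between the axis points $\zeta$ and $\zeta'$. The second kernel is at most $(2|x-\zeta||x-\zeta'|)^{-1}$, so $|\lambda|\le\nu^2/2$. Differentiation under the integral gives \eqref{weyl}. For finite chains these are the solutions of \cite{BW,IK}. On the $j$-th gap $\lambda=-\Phi_j$, where
\begin{equation}\label{Phi}
\Phi_j=\sum_{i\le j<k}\Phi_{ik},\qquad
\Phi_{ik}=\int_{I_i}\!\int_{I_k}\frac{d\zeta\,d\zeta'}{(\zeta-\zeta')^2}\ \ge\ \frac{4m_im_k}{(z_k-z_i)^2}.
\end{equation}
We call $\Phi_j$ the \emph{tension} of the gap. It is zero on the two unbounded gaps of a finite chain. Let $U_j$ and $\lambda_j$ denote the functions \eqref{nulambda} for the single rod $I_j$.

\begin{lemma}\label{lambda}
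If the height $z$ of $x$ lies between $I_{j-1}$ and $I_{j+1}$, then
\[
0\le\lambda_j(x)-\lambda(x)\le\Phi_{j-1}+\Phi_j+\Big(\int_{\zeta\notin I_j}\frac{\rho\,d\mu(\zeta)}{|x-\zeta|^2}\Big)^2 .
\]
\end{lemma}

\begin{proof}
Two distinct rods with $i\le j\le k$ contribute at most $\Phi_{ik}$. If $\zeta$ and $\zeta'$ lie on the same side of $I_j$, the angle is acute. Then $1-\cos\angle\le\sin^2\angle=\rho^2(\zeta-\zeta')^2|x-\zeta|^{-2}|x-\zeta'|^{-2}$.
\end{proof}

\subsection{}\label{horizon}
Consider one rod $I_j$, and normalize $m_j=1$, $z_j=0$. Define $\xi\ge1$ and $t\in[-1,1]$ by $\rho^2=(\xi^2-1)(1-t^2)$, $z=\xi t$. Then
\begin{equation}\label{J}
e^{2U_j}=\frac{\xi-1}{\xi+1},\qquad J:=e^{2\lambda_j-2U_j}=\frac{(\xi+1)^2}{\xi^2-t^2}\ge1 .
\end{equation}
The 4-metric of $(U_j,\gamma[\lambda_j])$ is the Riemannian Schwarzschild metric
\[
G_S=\frac{\xi-1}{\xi+1}d\tau^2+\frac{\xi+1}{\xi-1}d\xi^2+(\xi+1)^2g_{S^2},
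\]
with $t$ the height function on $S^2$. When $\tau$ has period $8\pi$, this is a smooth metric on $\cS=\R^2\times S^2$.

Let $T_c$ be the operation on covariant tensors which replaces $d\phi$ by $e^{-c}d\phi$. Let $w,y$ be smooth functions of $(\xi,t)$ such that
\begin{equation}\label{reg}
y-2w=h\ \text{ on }\{\xi=1\},\qquad y=c\ \text{ on }\{t=1\},
\end{equation}
for constants $h$ and $c$. After $\tau$ is replaced by $e^h\tau$, the 4-metric of $(U_j+w,\gamma[\lambda_j+y])$ is $T_cS^*G_S$, where
\begin{equation}\label{S}
S=e^{y-w}\big(\Id+(e^{2w-y+h}-1)\pi_\tau+(e^{c-y}-1)\pi_\phi\big).
\end{equation}
Here $\pi_\tau,\pi_\phi$ are the orthogonal projections onto $\partial_\tau,\partial_\phi$. Since $(\xi-1)\pi_\tau$ and $(1-t^2)\pi_\phi$ are smooth on $\cS$, the field $S$ is smooth on $\{t>-1\}$. The same holds with the two poles exchanged. Thus the rod opens up into a smooth spherical horizon, provided the adjacent cone angles are $2\pi$.

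The conditions \eqref{reg} hold for $w=\nu-U_j$ and $y=\lambda-\lambda_j$. Indeed $w$ is a smooth function of $(\rho^2,z)$ near $I_j$. Write $y=y'+y''$, where $y''$ solves \eqref{weyl} for $w$ alone. Then $y''$ is a smooth function of $(\rho^2,z)$ and is constant on $\{\rho=0\}$. For the cross term, \eqref{weyl} becomes
\begin{equation}\label{cross}
\partial_\xi y'=2(1-t^2)\,w_\rho/\rho,\qquad \partial_ty'=2w_z .
\end{equation}
This gives \eqref{reg}, and bounds the derivatives of $y$ in terms of those of $w$.

Returning to general $m_j$, put $\Lambda_j=2m_j(t-1)$. The case $w=z$ of \eqref{cross} shows that
\begin{equation}\label{Lambda}
\cR(\Lambda_j)=4\,dU_j\,dz .
\end{equation}
On the axis, $\Lambda_j=0$ above $I_j$ and $\Lambda_j=-4m_j$ below $I_j$, while $\Lambda_j-2z$ is constant on $I_j$. Also $|\nabla^p\Lambda_j|\le C_pm_j|x-z_j|^{-p}$ for $|x-z_j|\ge2m_j$.

\subsection{}
We use Hardy's inequality in two forms. Let $d$ be the distance to a subspace of codimension $2$ or $3$, and work on a union of normal balls. If $f$ vanishes on the subspace, then
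\begin{equation}\label{hardy}
\|f/d\|_{L^6}\le C\|\nabla f\|_{L^6},\qquad \|f/d^2\|_{L^6}\le C\|\nabla f/d\|_{L^6}.
\end{equation}
Locally one also has $\|f/d\|_{L^{6/5}}\le C\|f\|_{W^{1,6/5}}$, with no vanishing condition.

\begin{lemma}\label{cone}
Let $Q\subset\R^2\times\R^2$ be a bounded Lipschitz domain, invariant under rotations $\partial_\phi$ of the second factor. Consider metrics $G\in W^{2,6}(Q)$ invariant under the rotation by $\pi/2$. Then $(c,G)\mapsto T_c^{-1}\Ric(T_cG)$, computed on $\{\rho>0\}$, is a smooth map into $L^6(Q)$. Its derivatives are bounded in terms of $|c|$, $\|G\|_{W^{2,6}}$ and $\|G^{-1}\|_{L^\infty}$.
\end{lemma}

\begin{proof}
Conjugating the connection of the flat metric $T_cG_E$ by $T_c$ gives $\nabla^c=\nabla+(e^c-1)\mathcal D$, where $\mathcal D=d\phi\otimes\cL_{\partial_\phi}$. The map in question has the form
\[
G^{-1}*\nabla^c\nabla^cG+G^{-1}*G^{-1}*\nabla^cG*\nabla^cG .
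\]
As $W^{1,6}\subset C^0$, it suffices to show that $\mathcal D$ is bounded from $W^{2,6}$ to $W^{1,6}$ on invariant 2-tensors, and from $W^{1,6}$ to $L^6$ on invariant 3-tensors.

We have $\mathcal Dk=\mathcal Dk^\perp$, where $k^\perp$ is $k$ minus its rotational average. A tensor of rank at most $3$ which is fixed by the rotation by $\pi/2$ is fixed by all rotations. So $k^\perp$ vanishes on $\{\rho=0\}$, and in the first case $\nabla k^\perp$ does too. Now apply \eqref{hardy}.
\end{proof}

Finally, let $\jx=(1+|x|^2)^{1/2}$, and for functions or tensors on $\R^3$ put
\[
\|f\|_*=\|\jx^2f\|_{L^6},\qquad \|\psi\|_\cW=\sum_{p\le2}\|\jx^p\nabla^p\psi\|_{L^6}.
\]
Then $\Delta$ is an isomorphism from $\cW$ onto $\{\|f\|_*<\infty\}$, see \cite[\S1]{Ba}. The Sobolev inequality gives
\begin{equation}\label{sob}
\jx^{1/2}|\psi|+\jx^{3/2}|\nabla\psi|\le C\|\psi\|_\cW .
\end{equation}

\section{Chains in Equilibrium}

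The first lemma is the analogue of the usual convexity proof of Moulton's theorem on collinear central configurations \cite{Mo}.

\begin{lemma}\label{moulton}
Given masses $m_0,\dots,m_N$ and positive numbers $f_0,\dots,f_{N-1}$, there is a unique chain with these masses, with $z_0=0$, and with $\Phi_j=f_j$. It depends continuously on the $f_j$.
\end{lemma}

\begin{proof}
Regard $\sum_{i<k}\int_{I_i}\int_{I_k}|\zeta-\zeta'|^{-1}d\zeta\,d\zeta'$ as a function of the gap lengths $l\in[0,\infty)^N$. It is positive, continuous and strictly convex. Its derivative in $l_j$ is $-\Phi_j$, which tends to $-\infty$ as $l_j\to0$. After adding $\sum f_jl_j$ we get a proper, strictly convex function. Its minimum is interior and is its only critical point. Continuity follows from uniqueness.
\end{proof}

\begin{lemma}\label{spread}
Suppose $n+1$ consecutive rods have masses at least $m$, where $n\ge2$, and the gaps between them have tension at most $F$. Then the distance $L$ between the first and last centers satisfies
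\[
L\ge mn\sqrt{F^{-1}\log(n/2)} .
\]
\end{lemma}

\begin{proof}
Summing over these rods and using \eqref{Phi},
\[
FL\ge\sum_j\Phi_j(z_{j+1}-z_j)\ge\sum_{i<k}\Phi_{ik}(z_k-z_i)\ge\sum_{i<k}\frac{4m^2}{z_k-z_i}.
\]
For $q\le n/2$ there are at least $n/2$ differences $z_{i+q}-z_i$, and their sum is at most $qL$. So the sum of their reciprocals is at least $n^2/(4qL)$. Summing over $q$ gives $FL^2\ge m^2n^2\log(n/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{moulton} there is a chain with masses $m_{-N},\dots,m_N$, with $z_0=0$, and with tension $F$ in every bounded gap. If $l_j$ is the length of the $j$-th gap, then
\begin{equation}\label{gaps}
\Phi_{j,j+1}\le\Phi_j,\qquad \Phi_{ik}\le4m_im_k\,l_j^{-2}\quad(i\le j<k).
\end{equation}
These inequalities bound $l_j$ below and above, independently of $N$. Pass to a subsequence along which every $z_j$ converges as $N\to\infty$. By \eqref{gaps} and dominated convergence, all tensions of the limit equal $F$. For large $k$, Lemma \ref{spread} gives
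\begin{equation}\label{escape}
z_{2^{k+1}}-z_{2^k}\ge\tfrac12\,2^km_{2^{k+1}}\sqrt{k/F}.
\end{equation}
By \eqref{masses} and monotonicity, the sum of the right sides diverges. Hence $z_j\to\infty$, and likewise $z_{-j}\to-\infty$. So the limit is a chain.

Take $U=\nu$ and $\gamma=\gamma[\lambda+F]$. Since $\lambda+F$ vanishes on every gap, the solution is smooth on the axis. By \S\ref{horizon}, each rod is a smooth spherical horizon. The flux of $u$ with respect to $g$ equals the Euclidean flux of $\nu$, so its mass is $m_j$.

The integral in Lemma \ref{lambda} is at most $\pi/2$, and $\nu\le U_j\le0$. With \eqref{J} this gives $g\ge c\,g_E$ for some $c>0$, so $g$ is complete. Finally, $\nu$ and $\lambda$ tend to zero uniformly as $\rho\to\infty$.
\end{proof}

\begin{remark}
For any chain, the cone singularities can be removed by the additive constant in $\lambda$ exactly when all tensions are equal, as happens for the periodic solutions of \cite{My,KN}. With two or more rods the common tension is positive. So the conical asymptotics in Theorem \ref{B} cannot be avoided.
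\end{remark}

\section{Initial Estimates for the Approximate Solutions}

\subsection{}
From now on $\eps$ is small, and
\[
F=\eps^3,\qquad m_0=\eps,\qquad m_j=\eps^2\,2^{-k}(k+1)^{-3/2}\quad\text{for }2^k\le j<2^{k+1}.
\]
Thus $\sum_{j\ge1}m_j\le3\eps^2$, and $m_{j+1}\le m_j\le6m_{j+1}$ for $j\ge1$. A chain $I_0,\dots,I_N$ with these masses is \emph{admissible} if $z_0=0$, $\Phi_0=F$, and $\Phi_j\in[F/2,2F]$ for $1\le j<N$. By \eqref{Phi} we then have $z_1\ge2$.

Constants $C$ are independent of $\eps$, of $N$, of the admissible chain, and of the parameters $R,n,\kappa,\sigma$ below. Constants $C_n$ may depend on $n$.

Let $\Gamma\subset O(3)$ be the symmetry group of the cube. The black holes will be centered at the points of $\Gamma\cdot\{z_0,\dots,z_N\}$. Let $D(x)$ be the distance to this set, and $\varrho(x)\le D(x)$ the distance to the coordinate axes. All objects on $\R^3$ will be $\Gamma$-invariant. We describe them on the region $\{z\ge|x_1|,|x_2|\}$, where the nearest center is one of the $z_j$. Put $r_i=|x-z_i|$.

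\begin{lemma}\label{density}
An interval of length $l$ containing at least two centers contains centers of total mass at most $C\eps l$. Consequently, if $z_j$ is the center nearest to $x$, then
\begin{equation}\label{dens}
\sum_{i\ne j,\ r_i\le d}m_i\le C\eps d\qquad\text{for all }d>0,
\end{equation}
\begin{equation}\label{nubound}
|\nabla^p(\nu-U_j)|\le C_p\,\eps\,(D+m_j)^{-p}\quad(p\ge1),\qquad |\lambda-\lambda_j|\le C\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
If the interval contains $z_0$, then $l\ge2$ and the claim is clear. Otherwise let $T$ be the total mass. The masses are non-increasing with successive ratios at most $6$, so some gap divides them into two groups of mass at least $T/7$. Then $4(T/7)^2l^{-2}\le2F$, so $T\le5\eps^{3/2}l$.

This gives \eqref{dens}, and in particular $m_i\le C\eps r_i$ for $i\ne j$. It also gives $m_j\le C\eps|z_i-z_j|\le C\eps r_i$. Summing over dyadic ranges of $r_i$, and using Lemma \ref{lambda}, gives \eqref{nubound}.
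\end{proof}

\subsection{}
For small $s$, glue eight equilateral spherical triangles with angles $\pi e^{-s}/2$ in the pattern of the octahedron. This gives $\Gamma$-invariant metrics $h_s$ of curvature $1$ on $S^2$, with six cone points. Parametrize them so that they depend smoothly on $s$ away from the vertices, $h_0$ is round, and $h_s=d\theta^2+e^{-2s}\sin^2\theta\,d\phi^2$ for $\theta\le\pi/6$. Then
\[
\gamma_s=e^{2s}(dr^2+r^2h_s),\qquad r=|x|,
\]
is flat away from the axes, and it equals $\gamma[s]$ on $\mathcal C=\{\rho<z/2\}$. The function $1/r$ is $\gamma_s$-harmonic.

For the central hole we use the Schwarzschild solution in spherical form:
\[
U^0=\tfrac12\log\frac{r-\eps}{r+\eps},\qquad \gamma^0=dr^2+(r^2-\eps^2)g_{S^2},\qquad \xi_0=r/\eps .
\]
For $j\ge1$ let $\xi_j$ be the coordinate of \S\ref{horizon} for $I_j$. Put $H_j(R)=\{\xi_j<R\}$. This is a convex set lying between the balls of radii $(R-1)m_j$ and $Rm_j$ about $z_j$. For fixed $R$ and small $\eps$, these sets and their images under $\Gamma$ are disjoint. Sums and unions over the holes will include these images.

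Fix a smooth function $0\le\chi\le1$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $\eta=\chi(4\rho/z)$ and $\tilde\Lambda_i=\chi(r/2z_i)\Lambda_i$. Given numbers $a_1,\dots,a_N$ of absolute value at most $1$, set
\[
s=F+4\sum_{i\ge1}m_ia_i,\qquad \Xi=s+\eta\Big(\lambda+\sum_{i\ge1}a_i\tilde\Lambda_i\Big),\qquad U^1=U^0+\eta(\nu-U^0).
\]
Let $\gamma^1$ be $\gamma[\Xi]$ on $\mathcal C$, and $\gamma_s$ outside the six images of $\mathcal C$. Define
\[
(U,\gamma)=\chi(4r)\,(U^0,\gamma^0)+(1-\chi(4r))\,(U^1,\gamma^1).
\]
On the $j$-th gap, $\Xi$ has the constant value
\begin{equation}\label{cj}
c_j=F-\Phi_j+4\sum_{1\le i\le j}m_ia_i .
\end{equation}
Since $c_0=0$, the metric $\gamma$ is smooth on $\{\eps<r\le1\}$.

The unknown is a pair $v=(\psi,K)$. Here $\psi\in\cW$ is a function which is affine on each $H_j(4)$. The static symmetric 2-tensor $K$ is defined outside the central ball and the rods $I_j$, $j\ge1$. By symmetry, $d\psi(0)=0$ and $d\psi(z_i)=a_i\,dz$ for some numbers $a_i$. \emph{We use these $a_i$ in the definition of $\gamma$.} Write $\gamma=g_E(A\cdot,A\cdot)$ with $A$ symmetric and positive, and set
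\begin{equation}\label{G}
\Theta=\operatorname{diag}(e^{U+\psi},e^{-U-\psi}A),\qquad G(v)=\Theta^*(G_E+K).
\end{equation}
Thus $G(\psi,0)$ is the 4-metric of $(U+\psi,\gamma)$. Away from the axes, define the error $E(v)$ by
\[
\Ric_{G(v)}=e^{2U+2\psi}\,\Theta^*E(v).
\]

\subsection{}
We cover space by \emph{cells} $Q$ with bounded overlap, each with a center $x_Q$ and a scale $\ell_Q$. The \emph{hole cells} are the sets $H_j(4)$, with $\ell_Q=m_j$. The \emph{flat cells} are balls which cover the complement of $\bigcup H_j(3)$ and are centered in that complement; for them $\ell_Q=D(x_Q)$. Each flat cell either has its center on an axis and radius $\ell_Q/10$, or has $\varrho(x_Q)\ge\ell_Q/20$ and radius $\ell_Q/100$. We choose the cover so that it carries a partition of unity with gradients $O(1/\ell_Q)$.

Dilate each cell by $1/\ell_Q$, treating the components of tensors as functions. On a flat cell put
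\[
G_Q=G_E,\qquad K^Q=K,\qquad f_Q=\ell_Q^2f .
\]
On $Q=H_j(n)$, with $\ell_Q=m_j$, let $(U_S,\gamma_S)$ be the Schwarzschild pair of that hole, and let $\Theta_S$ be formed from it as in \eqref{G}. Put
\[
G_Q=G_S,\qquad K^Q=\Theta_S^*K,\qquad f_Q=\ell_Q^2e^{2U_S}\Theta_S^*f .
\]
These are tensors on $\{\xi<n\}\subset\cS$. With $\alpha_Q=\langle x_Q\rangle^2\ell_Q^{-3/2}$, define Banach spaces $\cX$ and $\cY$ by
\[
\|v\|_\cX=\|\psi\|_\cW+\Big(\sum_Q\alpha_Q^6\|K^Q\|_{W^{2,6}}^6\Big)^{1/6},\qquad
\|f\|_\cY=\Big(\sum_Q\alpha_Q^6\|f_Q\|_{L^6}^6\Big)^{1/6}.
\]
Note that $\alpha_Q\ge1$.

Outside the hole cells, the norms of $f$ and $K$ are uniformly equivalent to $\|f\|_*$ and $\sum_{p\le2}\|D^{p-2}\nabla^pK\|_*$. On $Q=H_j(n)$ with $n\eps$ small, they are equivalent, uniformly in $n$, to $\alpha_Q$ times
\begin{equation}\label{Snorm}
\|f_Q\|_{L^6(\cS)}\qquad\text{and}\qquad \|K^Q\|_\cS:=\sum_{p\le2}\|\xi^{p-2}\nabla^pK^Q\|_{L^6(\cS)} .
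\end{equation}

In the rest of this section $\sigma$ is small, $\eps\le\sigma$, and $\|v\|_\cX<\sigma$. In statements about $H_j(n)$, $\sigma$ is small depending on $n$. For $j\ge1$ the parts $\{t>-\frac12\}$ and $\{t<\frac12\}$ of $H_j(n)$ are treated separately.

\begin{lemma}\label{local}
Let $Q$ be a flat cell or a region $H_j(n)$. After a constant rescaling of $\tau$,
\[
G(v)=\mathrm{const}\cdot T_cS^*(G_Q+K^Q),\qquad \Ric_{G(v)}=T_c\big(b\,S^*E(v)_Q\big),
\]
where $c$ is a number, $S$ an endomorphism field and $b$ a function. The triple $\mathfrak p=(c,S,b)\in\R\times W^{2,6}\times W^{2,6}$ is a $C^1$ function of $\psi$. Let $\mathfrak p_0=(0,\Id,1)$.

On a flat cell with nearest center $z_j$, the quantities $\mathfrak p$, $S^{-1}$, $b^{-1}$ and $D_\psi\mathfrak p$ are bounded by $C$, and $\|\mathfrak p-\mathfrak p_0\|\le C(\sigma+m_j/\ell_Q)$. On $H_j(n)$ we have $\|D_\psi\mathfrak p\|\le C_n$ and $\|\mathfrak p-\mathfrak p_0\|\le C_n\sigma$.
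\end{lemma}

\begin{proof}
On a flat cell put $V=U+\psi-(U+\psi)(x_Q)$ and $b=e^{2V}$. If $Q$ meets the $i$-th gap, take $c=c_i$; otherwise take $c=0$. Let $S$ be $\operatorname{diag}(e^V,e^{-V}A)$, with the $\phi$-direction multiplied by $e^c$.

By \eqref{nubound}, the rescaled derivatives of $U$ are $O(\eps+m_j/\ell_Q)$. By \eqref{nubound} and \eqref{weyl}, so are $\lambda$ and its rescaled derivatives. The function $\psi-\psi(x_Q)$ has rescaled $W^{2,6}$ norm at most $C\|\psi\|_\cW$. The number $s-F$, and the function $\sum a_i\tilde\Lambda_i$ with its rescaled derivatives, are $O(\eps^2\|\psi\|_\cW)$. Near the axis, $\Xi-c$ is smooth, axially symmetric and zero on the axis. So it is divisible by $\rho^2$, and $S$ is regular there. This proves the claims for flat cells.

On $H_j(n)$, $j\ge1$, put $w=\nu-U_j+\psi$ and $y=\Xi-\lambda_j$. Near $I_j$ we have $\psi=a_jz+\mathrm{const}$. On $I_j$ the functions $\Lambda_j-2z$ and $\tilde\Lambda_i$, $i\ne j$, are constant. Hence \eqref{reg} holds, with $c=c_j$ at one pole and $c=c_{j-1}$ at the other. Take $S$ to be $e^{w(z_j)}$ times the field \eqref{S}, and $b=e^{2w-2w(z_j)}$. The bounds follow from \eqref{nubound} and \eqref{cross}. For $j=0$ use the same formulas with $w=\psi$ and $y=c=0$.
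\end{proof}

The linearization of $E$ in flat space is
\[
L(\psi,K)=(\Delta\psi)(g_E-d\tau^2)+\Ric'_{G_E}K .
\]

\begin{proposition}\label{est}
The map $E$ is $C^1$ from $\{\|v\|_\cX<\sigma\}$ to $\cY$, and the following hold.

{\rm(a)} $\|E(0)\|_\cY\le C\eps^2$.

{\rm(b)} Let $R\ge4$ and $\dot v=(\dot\psi,\dot K)$. Suppose $\dot\psi$ is affine and $\dot K=0$ on each $H_j(R)$. Then
\[
\|DE(v)\dot v-L\dot v\|_\cY\le C(R^{-1}+\sigma)\|\dot v\|_\cX .
\]

{\rm(c)} If $\dot v=(0,\dot K)$ and $Q=H_j(n)$, then
\[
\|(DE(v)\dot v)_Q-\Ric'_{G_S}\dot K^Q\|_{L^6}\le C_n\sigma\|\dot K^Q\|_{W^{2,6}} .
\]
\end{proposition}

\begin{proof}
\textbf{Step I.} By Lemmas \ref{cone} and \ref{local}, $E(v)_Q$ is a smooth function of $(\mathfrak p,K^Q)$ with bounded first and second derivatives. Its derivative in $K^Q$ at $(\mathfrak p_0,0)$ is $\Ric'_{G_Q}$. This gives (c). After summing over the cells, it also gives (b) when $\dot\psi=0$.

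The derivative of $E(\psi,K)-E(\psi,0)$ in the direction $\dot\psi$ is bounded on each cell by $C\|K^Q\|_{W^{2,6}}\|\dot\psi\|_\cW$. It is therefore bounded in $\cY$ by $C\sigma\|\dot\psi\|_\cW$. It remains to study $E(\psi,0)$.

By \eqref{ricG}, $E(\psi,0)=(A^{-1})^*\mathsf T+\mathsf H\,(g_E-d\tau^2)$, where
\[
\mathsf T=\Ric_\gamma-2\,d(U+\psi)^2,\qquad \mathsf H=\Delta_\gamma(U+\psi).
\]
Both vanish on $H_0(4)$. On the other hole cells, $\mathsf H=0$ and $\mathsf T$ involves only $d\rho$ and $dz$. There the $G_S$-norm of $\mathsf T$ is $J^{-1}$ times its Euclidean norm, and the volume form is $J$ times the Euclidean one. Since $J\ge1$, the Euclidean $L^6$ norm controls the norm on $\cS$. The relative variation of $A$ with $\psi$ is $O(\eps^2\|\dot\psi\|_\cW)$. So it suffices to prove
\begin{equation}\label{goal}
\|\mathsf T\|_*+\|\mathsf H\|_*\le C\eps^2\ \text{ at }\psi=0,\qquad
\|\dot{\mathsf T}\|_*+\|\dot{\mathsf H}-\Delta\dot\psi\|_*\le C(R^{-1}+\sigma)\|\dot\psi\|_\cW ,
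\end{equation}
where dots denote derivatives in the direction $\dot\psi$. By \eqref{sob},
\begin{equation}\label{far}
\Big\|\sum_{i\ge1}m_i|\dot a_i|\,r^{-2}\,\mathbf 1_{\{1/4\le r\le4z_i\}}\Big\|_*\le C\sum_{i\ge1}m_iz_i^{-3/2}z_i^{1/2}\|\dot\psi\|_\cW\le C\eps^2\|\dot\psi\|_\cW .
\end{equation}

\textbf{Step II.} Let $\Omega=\{\rho<z/4,\ r>1/2\}$, and consider first the complement of its images. Let $\psi=0$. Then $\mathsf T$ and $\mathsf H$ vanish for $r\le1/4$. For $1/4\le r\le1/2$, the pair $(U,\gamma)$ differs from $(-\eps/r,g_E)$ by $O(\eps^2)$. For $r\ge1/2$, it differs from $(-\eps/r,\gamma_F)$ by $O(\eps^2/r)$. The corresponding bounds hold for derivatives. So $\mathsf T$ and $\mathsf H$ are $O(\eps^2r^{-3})$, as required.

Now let $\psi$ be general. Every $\gamma_s$ is flat, so the variation of $\Ric_\gamma$ is bounded by $C$ times the function in \eqref{far}. Since $\dot\psi$ is constant for $r\le R\eps$,
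\[
|dU||d\dot\psi|+|(\Delta_\gamma-\Delta)\dot\psi|\le C(R^{-1}+\sigma)\big(|\nabla^2\dot\psi|+r^{-1}|\nabla\dot\psi|\big),
\]
and \eqref{hardy} applies to $\nabla\dot\psi$ at the origin. The variation of $\Delta_\gamma$ is supported in $\{r\ge1/4\}$. Applied to $U+\psi$, it contributes at most $C\eps^2\|\dot\psi\|_\cW$. Finally, $\|d\psi\,d\dot\psi\|_*\le C\sigma\|\dot\psi\|_\cW$ on all of $\R^3$, by \eqref{sob}. This proves \eqref{goal} outside $\Omega$.

\textbf{Step III.} On $\Omega$ we have $U=\nu$ and $\gamma=\gamma[\Xi]$. By \eqref{R} and \eqref{lap},
\[
\mathsf T=B(\psi)-2\,d\psi^2,\qquad B(\psi)=\sum_{i\ge1}a_i\cR(\tilde\Lambda_i)-4\sum_{i\ge0}dU_i\,d\psi,
\]
\[
\mathsf H=e^{-2\Xi}\Delta\psi+(1-e^{-2\Xi})\rho^{-2}\psi_{\phi\phi}.
\]
Both vanish at $\psi=0$. The transverse gradient of $\psi$ vanishes on the axis, so \eqref{hardy} gives $\|\rho^{-2}\psi_{\phi\phi}\|_*\le C\|\psi\|_\cW$ on $\Omega$. Also $|\Xi|\le C(R^{-1}+\sigma)$ outside the sets $H_j(R)$. This gives the bound for $\dot{\mathsf H}$.

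Since $B$ is linear, it remains to show that
\begin{equation}\label{Bbound}
\|B(\dot\psi)\|_*\le C(R^{-1}+\eps)\|\dot\psi\|_\cW\quad\text{on }\Omega .
\end{equation}
Fix $x\in\Omega$. The terms with $r_i>r/4$ are bounded by $C\eps r^{-2}|\nabla\dot\psi|$ plus $C$ times the function in \eqref{far}. If $r_i\le r/4$, then $\tilde\Lambda_i=\Lambda_i$ near $x$. By \eqref{Lambda}, the two terms with index $i$ then add up to
\[
-4\,dU_i\,\big(d\dot\psi(x)-d\dot\psi(z_i)\big),
\]
which vanishes if $x\in H_i(R)$.

Group the remaining indices according to $d/2<r_i\le d$, where $d$ is a power of $2$ with $\rho\le d\le r/2$. By \eqref{dens}, each group has mass at most $C(\eps+R^{-1})d$. By Morrey's inequality it contributes at most $C(\eps+R^{-1})g_d(x)$, where
\[
g_d(x)=\Big(d^{-3}\int_{B(x,d)}|\nabla^2\dot\psi|^4\Big)^{1/4}.
\]
The mean of $d/\rho$ over any ball of radius $d$ is bounded. So H\"older's inequality gives
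\[
g_d(x)^6\le Cd^{-3}\int_{B(x,d)}\Big(\frac{\rho(x')}{d}\Big)^{1/2}|\nabla^2\dot\psi(x')|^6dx',
\qquad \Big(\sum_{d\ge\rho}g_d\Big)^6\le C\sum_{d\ge\rho}\frac d\rho\,g_d^6 .
\]
In the integral, $\rho(x')\le2d$ and $\langle x'\rangle$ is comparable to $\jx$. Multiply by $\jx^{12}$ and integrate in $x$ first, using the same bound on the mean of $d/\rho$. We obtain
\[
\Big\|\sum_d g_d\Big\|_*^6\le C\int\sum_{d\ge\rho(x')/2}\Big(\frac{\rho(x')}d\Big)^{1/2}\langle x'\rangle^{12}|\nabla^2\dot\psi|^6dx'\le C\|\dot\psi\|_\cW^6 .
\]
This proves \eqref{Bbound}, and hence the proposition.
\end{proof}

We will not fix a gauge. Instead we use the fact that $E(v)$ almost satisfies the Bianchi identities of the model metrics.

\begin{lemma}\label{bianchi}
{\rm(a)} For $Q=H_j(n)$ and smooth vector fields $W$ supported in $\{\xi<n\}\subset\cS$,
\[
\Big|\int_\cS\langle\overline{E(v)_Q},\nabla W\rangle\Big|\le C_n\sigma\|E(v)_Q\|_{L^6}\|W\|_{W^{1,6/5}} .
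\]
{\rm(b)} For smooth $W$ with compact support in $\R^3\setminus\bigcup H_j(R)$, using the Euclidean metric,
\[
\Big|\int\langle\overline{E(v)},\nabla W\rangle\Big|\le C(R^{-1}+\sigma)\int|E(v)|\big(|\nabla W|+\varrho^{-1}|W|\big).
\]
\end{lemma}

\begin{proof}
Let $\sigma'$ be $C_n\sigma$ in case (a) and $C(R^{-1}+\sigma)$ in case (b). Work on $H_j(n)$ or on a flat cell meeting the support of $W$. Let $d$ be the distance to the axis in the model metric $G_Q$.

By Lemma \ref{local} and the embedding $W^{2,6}\subset C^1$, the normalized metric $G(v)$ differs from $G_Q$ by $O(\sigma')$. Their connections differ by $O(\sigma'/d)$, and $\Ric_{G(v)}$ differs from $E(v)_Q$ by $O(\sigma')|E(v)_Q|$. For $W$ supported away from the axis, the Bianchi identity of $G(v)$ says that $\int\langle\overline{\Ric},\nabla W\rangle=0$. Hence
\[
\Big|\int\langle\overline{E(v)_Q},\nabla W\rangle_{G_Q}\Big|\le C\sigma'\int|E(v)_Q|\big(|\nabla W|+d^{-1}|W|\big).
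\]
Since $|E(v)_Q|/d$ is integrable, a cutoff extends this to all $W$. Hardy's inequality now gives (a), and the partition of unity gives (b).
\end{proof}

\section{Existence of Solutions with Finitely Many Black Holes}

\subsection{}
We need two linear results. The first is proved in the Appendix.

\begin{proposition}\label{schw}
There is an $O(3)$-equivariant linear operator $P$ on static symmetric 2-tensors on $\cS$, with $\|Pf\|_\cS\le C\|f\|_{L^6}$, which has the following property. For all $R\ge4$ and $\kappa>0$ there is $n\ge4R$ such that, if
\[
\Big|\int_\cS\langle\bar f,\nabla W\rangle\Big|\le n^{-1}\|f\|_{L^6}\|W\|_{W^{1,6/5}}
\]
for all $W$ supported in $\{\xi<n\}$, then $\|\Ric'Pf-f\|_{L^6(\xi<2R)}\le\kappa\|f\|_{L^6}$.
\end{proposition}

\begin{lemma}\label{gauge}
For each $\Gamma$-invariant symmetric 2-tensor $k\in\cW$ on $\R^3$ there is a $\Gamma$-invariant vector field $Y$, depending linearly on $k$ and not on the chain, such that $k-\cL_Yg_E$ has vanishing 1-jet at every center, and
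\[
\sum_{p\le3}\|\jx^{p-1}\nabla^pY\|_{L^6}+\sum_{p\le2}\|D^{p-2}\nabla^p(k-\cL_Yg_E)\|_*\le C\|k\|_\cW .
\]
\end{lemma}

\begin{proof}
By symmetry, the 1-jet of $k$ at the origin is a constant multiple of $g_E$. It is removed by a multiple of the vector field $\chi(4r)x$. Along the $z$-axis, symmetry gives
\[
k=k_0(z)\,dz^2+k_1(z)(dx_1^2+dx_2^2)+2k_2(z)(x_1dx_1+x_2dx_2)\,dz+o(\rho).
\]
This is the 1-jet of $\cL_Yg_E$ whenever $Y$ has the transverse 2-jet
\begin{equation}\label{jet}
\tfrac12k_1(x_1\partial_1+x_2\partial_2)+\tfrac12\Big(\int_1^zk_0+(k_2-\tfrac12k_1')\rho^2\Big)\partial_z .
\end{equation}

We use the trace theorem for a line in $\R^3$ \cite{JW}. It states that the transverse derivatives of orders $p<q$ define a bounded map from $W^{q,6}(\R^3)$ onto the product of the Besov spaces $B^{q-p-1/3}_{6,6}(\R)$, and that this map has a bounded linear right inverse. Taking $q=2$, locally $k_0,k_1\in B^{5/3}_{6,6}$ and $k_2\in B^{2/3}_{6,6}$. Thus \eqref{jet} is locally the jet of a $W^{3,6}$ vector field.

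Decompose \eqref{jet} by a dyadic partition of unity in $z$, supported in $\{z>1/2\}$ and with sum $1$ on $\{z\ge1\}$. Rescale each piece, extend it, and cut it off inside $\mathcal C$. Add the pieces, average over the stabilizer of the positive $z$-axis, and extend by $\Gamma$. The first bound follows by scaling. For the integral in \eqref{jet} one uses Hardy's inequality
\[
\int_{1/2}^\infty\Big|z^{-1}\int_1^zk_0\Big|^6z^2dz\le C\int_{1/2}^\infty|k_0|^6z^2dz\le C\|k\|_\cW^6 .
\]

For the second bound, apply \eqref{hardy} along the axis on $\mathcal C\cap\{z\ge1\}$, where $D\ge\rho$. Apply it at the origin on $\{r\le3/2\}$, where $D\ge r/3$. Outside the images of $\mathcal C$ we also have $D\ge r/3$, which covers the remaining region.
\end{proof}

\subsection{}
The next result is the main step. It is an approximate Newton iteration in which the Bianchi identity supplies the solvability condition, an idea familiar from \cite{De}.

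\begin{proposition}\label{solve}
If $\eps$ is small enough, then for every $N$ and every admissible chain there is $v\in\cX$ with $E(v)=0$ and $\|v\|_\cX\le C\eps^2$. For fixed $N$ and $\eps$, the numbers $a_i$ depend continuously on the chain.
\end{proposition}

\begin{proof}
We will choose $R$ large and $\kappa$ small, then $n$ from Proposition \ref{schw}, and then $\sigma$ small. Let $v$ be given and put $e=\|E(v)\|_\cY$. Assume $\|v\|_\cX+Ce<\sigma$, so that all the pairs below lie in the ball of radius $\sigma$. We construct $v''$ with
\begin{equation}\label{improve}
\|v''-v\|_\cX\le Ce,\qquad \|E(v'')\|_\cY\le e/2 .
\end{equation}

\textbf{Step I.} We first remove the error near the holes. On each $Q=H_j(2n)$ set
\[
K_1^Q=-\chi(\xi/2R)\,P\big(\chi(\xi/n)E(v)_Q\big),
\]
and let $v'=v+(0,K_1)$. By \eqref{Snorm}, $\|v'-v\|_\cX\le Ce$.

Take $\sigma$ so small that $C_n\sigma\le\min(\kappa,1/n)$. By Lemma \ref{bianchi}(a), Proposition \ref{schw} applies on each hole. Combine it with Proposition \ref{est}(c) and sum sixth powers over the holes. This gives
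\begin{equation}\label{step1}
\|E(v')\|_\cY\le Ce,\qquad \|E(v')\,\mathbf 1_{\bigcup H_j(2R)}\|_\cY\le C\kappa e .
\end{equation}

\textbf{Step II.} Next we solve the flat problem. Let $f=\big(1-\sum\chi(\xi_j/R)\big)E(v')$, extended by zero to $\R^3$. By \eqref{step1}, $\|f\|_*\le Ce$ and $\|E(v')-f\|_\cY\le C\kappa e$.

A $\Gamma$-invariant vector field $W$ has mean zero on each sphere $\{r=\mathrm{const}\}$. The Poincar\'e and Hardy inequalities on these spheres give
\[
\|\jx^{-2}\varrho^{-1}W\|_{L^{6/5}}\le C\|\jx^{-2}\nabla W\|_{L^{6/5}} .
\]
Apply Lemma \ref{bianchi}(b) to $W$ times the cutoff in $f$. The gradient of this cutoff is $O(1/\varrho)$, and the term containing it is estimated by \eqref{step1}. For compactly supported invariant $W$ we get
\begin{equation}\label{almost}
\Big|\int\langle\bar f,\nabla W\rangle\Big|\le C(R^{-1}+\kappa+\sigma)\,e\,\|\jx^{-2}\nabla W\|_{L^{6/5}} .
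\end{equation}

Write $f=f_0(g_E-d\tau^2)+f'$, where $f'$ has no $d\tau^2$ term. The first summand is annihilated by $\beta$, so $\beta f=\beta f'$. Solve $\Delta\psi_2=-f_0$ and $\Delta k=2f'$ in $\cW$, and put $\omega=\beta k$. By \eqref{lin},
\[
L(\psi_2,k)=-f-\delta^*\omega,\qquad \Delta\omega=2\beta f,\qquad \|\psi_2\|_\cW+\|k\|_\cW\le Ce .
\]

To estimate $\omega$, let $Z$ be a smooth, compactly supported, invariant 2-tensor, and let $W=\Delta^{-1}\dv Z$. Then
\[
\int\langle\nabla\omega,Z\rangle=\int\langle\nabla\omega,\nabla W\rangle=-2\int\langle\bar f,\nabla W\rangle .
\]
The weight $\jx^{-12/5}$ belongs to the Muckenhoupt class $A_{6/5}$. So the weighted Calder\'on--Zygmund inequality \cite[Ch.~V]{St} gives $\|\jx^{-2}\nabla W\|_{L^{6/5}}\le C\|\jx^{-2}Z\|_{L^{6/5}}$. Since $W=O(r^{-2})$, a cutoff shows that \eqref{almost} applies to $W$. By duality,
\begin{equation}\label{step2}
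\|L(\psi_2,k)+f\|_*\le C(R^{-1}+\kappa+\sigma)e .
\end{equation}

\textbf{Step III.} We now modify $(\psi_2,k)$ so that Proposition \ref{est}(b) applies. Put $\chi_j=\chi(\xi_j/\sqrt R)$, and let $\mathcal J_j^p$ denote the Taylor polynomial of degree $p$ at the $j$-th center. Replace $\psi_2$ by $\psi_2-\sum\chi_j(\psi_2-\mathcal J_j^1\psi_2)$, and do the same for $k$.

The original $\psi_2$ and $k$ are harmonic on $H_j(R)$. By interior estimates, their second derivatives on $H_j(2\sqrt R)$ are bounded pointwise by $C(Rm_j)^{-1/2}$ times their $L^6$ norms on $H_j(R)$. So the change has $\cW$-norm at most $CR^{-1/4}e$, and \eqref{step2} remains true with $R^{-1/4}$ in place of $R^{-1}$.

Let $Y$ be given by Lemma \ref{gauge} for the new $k$, and put
\[
\tilde Y=Y-\sum\chi_j(Y-\mathcal J_j^2Y),\qquad K_2=k-\cL_{\tilde Y}g_E,\qquad v_2=(\psi_2,K_2).
\]
By Morrey's inequality, the third derivatives of $\chi_j(Y-\mathcal J^2_jY)$ are bounded in $L^6$ by those of $Y$ on $H_j(2\sqrt R)$. This field has vanishing 2-jet at the center. So Lemma \ref{gauge} and \eqref{hardy} give $\|v_2\|_\cX\le Ce$.

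On $H_j(\sqrt R)$ the function $\psi_2$ is affine. There $K_2$ is affine with vanishing 1-jet, hence zero. Also $Lv_2=L(\psi_2,k)$, because $\Ric'_{G_E}$ annihilates Lie derivatives of the metric. Let $v''=v'+v_2$. Proposition \ref{est}(b), with $\sqrt R$ in place of $R$, gives
\[
\|E(v'')\|_\cY\le C(R^{-1/4}+\kappa+\sigma)e .
\]
With a suitable choice of $R$, $\kappa$ and $\sigma$, this proves \eqref{improve}.

\textbf{Step IV.} Start from $v=0$ and iterate. By Proposition \ref{est}(a) and \eqref{improve}, for small $\eps$ the iterates stay in a ball of radius $C\eps^2$. They converge geometrically, uniformly in the chain, to a zero of $E$.

Now fix $N$ and $\eps$. Compare tensors belonging to nearby chains in the coordinates of $\cS$ on the hole cells, and in Euclidean coordinates elsewhere. Each iterate is obtained by finitely many operations: applying $E$, applying the fixed operators $P$, $\Delta^{-1}$ and $k\mapsto Y$, translating, multiplying by cutoffs, and taking jets at the centers. Each operation is jointly continuous in its argument and the centers, since translations act continuously on Sobolev spaces and $W^{1,6}\subset C^0$. So the numbers $a_i=\partial_z\psi(z_i)$ are uniform limits of continuous functions of the chain.
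\end{proof}

\begin{proposition}\label{balance}
If $\eps$ is small enough, then for every $N\ge2$ there is an admissible chain for which the solution of Proposition \ref{solve} has $c_j=0$ for all $j<N$.
\end{proposition}

\begin{proof}
By Lemma \ref{moulton}, admissible chains are parametrized continuously by $(\Phi_1,\dots,\Phi_{N-1})\in[F/2,2F]^{N-1}$. Consider the continuous map of this cube whose $j$-th component is $F+4\sum_{1\le i\le j}m_ia_i$. By \eqref{sob} we have $|a_i|\le C\eps^2$, so
\begin{equation}\label{force}
4\sum_{i\ge1}m_i|a_i|\le C\eps^4\le F/2 .
\end{equation}
Thus the cube is mapped into itself, and Brouwer's theorem gives a fixed point. At this point $c_j=0$ for $j<N$, by \eqref{cj}.
\end{proof}

\section{Completeness and Symmetry of the Limit Solutions}

The solutions of Proposition \ref{balance} have $6N+1$ black holes. Their only singularities are six cosmic strings, attached to the outermost holes. We now let $N\to\infty$.

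\begin{proof}[Proof of Theorem \ref{A}]
Fix a small $\eps$. We will rescale $g$ by $\eps^{-2}$ at the end.

\emph{Convergence.} By \eqref{gaps}, each gap length is bounded above and below independently of $N$. Pass to a subsequence along which $s$ and all $z_j$ and $a_j$ converge. For $k\ge2$ and $N\ge2^{k+1}$, Lemma \ref{spread} gives
\[
z_{2^{k+1}}-z_{2^k}\ge C^{-1}\eps^{1/2}/k .
\]
Hence $z_j\to\infty$ uniformly in $N$. So a given compact set meets a bounded number of rods, and for large $N$ it misses the six strings.

Since $\sum m_j<\infty$, the pairs $(U,\gamma)$ converge locally smoothly away from the rods. Near each rod, so do the functions $\nu-U_j$ and $\Xi-\lambda_j$ of $(\xi,t)$. After passing to a further subsequence, $\psi$ and $K$ converge weakly in $W^{2,6}$ and strongly in $C^1$ on each cell. The limit $G$ is therefore a Ricci-flat metric of class $W^{2,6}_{loc}$. This holds across the axes, since all $c_j$ vanish. It holds across each horizon when $\tau$ is given the appropriate period.

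Elliptic regularity shows that $G$ is real-analytic in harmonic coordinates, cf.~\cite{DK}. Its isometries are then analytic too. Near a horizon, the fixed set of the reflection in $\tau$ is an analytic hypersurface, and $\pm|\partial_\tau|$ is an analytic function on it which vanishes simply on the horizon. We obtain a solution $(M,g,u)$ of \eqref{static}, analytic up to the boundary, with the topology stated in (i).

\emph{Completeness and asymptotics.} We have $U\le0$, while $\psi$ and $K$ are uniformly small. So $u$ is bounded, and $g\ge C^{-1}g_E$ outside the hole cells. The values of $r$ on the hole cells form a set of finite measure. Hence every curve going to infinity has infinite length, and $g$ is complete.

Outside a conical neighborhood of the axes, $D$ is comparable to $r$. There $U$, $\lambda$, $\psi$, $K$ and $\sum a_i\tilde\Lambda_i$ all tend to zero at infinity. So $u\to1$ and $g-\gamma_s\to0$. With \eqref{force} this gives (iv).

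\emph{Masses and areas.} Apply Lemma \ref{local} on $H_j(4)$ with $\sigma=\eps$, and let $w_j=w(z_j)$ in the notation of its proof. The metric $G$ is regular at this horizon when $\tau$ has period $8\pi m_je^h$, where $h=-2w_j+O(\eps)$. Thus $|\nabla u|=e^{-h}/4m_j$ on the horizon. Its area is $16\pi m_j^2e^{-2w_j}(1+O(\eps))$. So its mass is $m_j(1+O(\eps))$.

Summing \eqref{dens} over dyadic distances gives $|w_j|\le C\eps\log(1/m_j)$. So the area is at most $Cm_j^{3/2}$. The non-central holes therefore have total mass $O(\eps^2)$ and total area $O(\eps^3)$. After $g$ is rescaled by $\eps^{-2}$, this is (ii). Lemma \ref{local} on $H_0(n)$ and elliptic regularity give (v).

\emph{Symmetry.} The manifold $M$ is simply connected and analytic. So a local Killing field which preserves $u$ extends to all of $M$ \cite{No}. The extension preserves $u$, hence is tangent to $\partial M$, and is complete. Let $\mathfrak k$ be the Lie algebra of these fields. It is invariant under $\Gamma$. A Killing field which vanishes on a hypersurface is zero, so $\mathfrak k$ embeds in the Killing algebra of the central sphere $\Sigma_0$. Thus $\dim\mathfrak k$ is $0$, $1$ or $3$.

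If $\dim\mathfrak k=1$, a generator has exactly two zeros on $\Sigma_0$, and they form a $\Gamma$-invariant set. This is impossible, because every orbit of $\Gamma$ on $\Sigma_0$ has at least six points.

If $\dim\mathfrak k=3$, the isometries of $M$ are transitive on $\Sigma_0$. A shortest geodesic from $\Sigma_0$ to the rest of $\partial M$ meets the boundary orthogonally at both ends. By transitivity, every normal geodesic from $\Sigma_0$ leaves $M$ after the same finite length. Since $\partial M$ is totally geodesic, every point of $M$ lies on such a geodesic. So $M$ would be compact, which is false.

Hence $\mathfrak k=0$, and (iii) follows.
\end{proof}

\begin{remark}
Theorem \ref{A} shows that asymptotic flatness of a static blow-up limit cannot be deduced from completeness, smoothness at the horizon, finite mass and bounded potential. We do not claim that these solutions occur as blow-up limits of Yamabe metrics.

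The horizon areas tend to zero along the rows, so the curvature is unbounded at infinity. We do not know whether a black hole solution with bounded potential and bounded curvature must be Schwarzschild. Nor does the construction decide Reiris' question \cite{Re} whether every solution with compact horizon of Myers/Korotkin--Nicolai type is one of the known axially symmetric ones.
\end{remark}

\appendix
\section{The Linearized Equations on the Schwarzschild Metric}

We prove Proposition \ref{schw}. Here $r=\xi+1$, so that $u^2=1-2/r$.

Near infinity, a static tensor on $\cS$ is a vector-valued function on an exterior domain of $\R^3$. On such tensors, $\Delta_L$ and $\nabla^*\nabla$ are asymptotic to $-\Delta$ at the rate $r^{-1}$. We use two standard facts about such operators \cite{LM,Ba}. They are Fredholm between weighted Sobolev spaces of non-integer growth rate. A homogeneous solution of growth $O(r^{1/2})$ tends to a constant at infinity.

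The first lemma is a form of the classical absence of static hair; an axially symmetric version is in \cite{Mc}. We prove it by linearizing the equations of Israel \cite{I}.

\begin{lemma}\label{nohair}
If $k$ is static, $\Delta_Lk=0$, and $k=O(r^{-5/2})$, then $k=0$.
\end{lemma}

\begin{proof}
By elliptic estimates, each derivative of $k$ gains a factor $r^{-1}$. The form $\beta k$ is harmonic and decays, so it vanishes by the maximum principle. Hence $\Ric'k=0$.

The vector field $W_1=\frac12r^2k_{\tau\tau}\partial_r$ is smooth on $\cS$, and $k-\cL_{W_1}G_S$ has no $\tau\tau$-component. Its mixed radial-spherical components are removed by a smooth field $W_2$ tangent to the spheres, found by integrating in $r$ from infinity. Then $W=W_1+W_2$ is $O(r^{-1/2})$. The tensor $k'=k-\cL_WG_S$ is $O(r^{-3/2})$. It is a solution of the linearized static equations which fixes $u$ and preserves the form
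\[
g=q^{-4}du^2+g_u,\qquad q=|\nabla u|^{1/2}.
\]

Let $H$ be the mean curvature of the level sets of $u$, and $A^\circ$ their trace-free second fundamental form. Put $p=u^2$. The static equations, the variation formula for $H$, and the Codazzi equation give
\[
H=-2qq_u,\qquad 8p\,q\,q_{pp}=\Delta_{g_u}(q^{-2})+q^{-2}|A^\circ|^2,\qquad \dv A^\circ-\tfrac12dH=u^{-1}d(q^2),
\]
where $d$ is taken along the level sets. On the Schwarzschild metric, $q=1/r=(1-p)/2$ and $A^\circ=0$. So the variation $\dot q$ determined by $k'$ satisfies
\[
p(1-p)^2\,\dot q_{pp}+\Delta_{S^2}\dot q=0 .
\]

The function $\dot q$ is smooth on $[0,1)\times S^2$ and is $O((1-p)^{5/2})$. Its spherical mean is affine in $p$, and hence zero. At $p=0$ the equation shows that $\dot q$ is constant, and hence zero. By the maximum principle $\dot q\equiv0$.

It follows that $\dot H=0$, and that the variation of $A^\circ$ is trace-free and divergence-free on $S^2$. So this variation vanishes. Thus $g_u^{-1}\dot g_u$ is independent of $u$. It tends to zero at infinity, so $k'=0$.

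Finally, $\nabla^*\nabla W=\beta k=0$ and $W$ decays. So $W=0$, and $k=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{schw}]
The norm $\|\cdot\|_\cS$ has growth rate $3/2$, so $\Delta_L$ is Fredholm from this space to $L^6$. Its cokernel consists of the static solutions in $L^{6/5}$. These are $O(r^{-5/2})$, so they vanish by Lemma \ref{nohair}. Hence $\frac12\Delta_L$ has a bounded right inverse $P$, which we average over $O(3)$.

Let $x^1,x^2,x^3$ be the products of $\xi$ with the coordinate functions of $S^2$. They are harmonic on $\cS$. The tensors $x^iG_S$ have finite norm, and
\[
\Delta_L(x^iG_S)=0,\qquad \beta(x^iG_S)=dx^i .
\]
By adding a combination of them to $Pf$, we arrange that $\omega=\beta Pf$ is orthogonal to each $dx^i$ in $L^2(\xi<2)$. The new $P$ is still bounded and equivariant. By \eqref{lin},
\[
f-\Ric'Pf=\delta^*\omega,\qquad \nabla^*\nabla\omega=2\beta f,\qquad \|\xi^{-1}\omega\|_{L^6}+\|\nabla\omega\|_{L^6}\le C\|f\|_{L^6}.
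\]

Suppose the assertion fails for some $R$ and $\kappa$. Then there are $f_n$ with $\|f_n\|_{L^6}=1$ and $\beta f_n\to0$ in $W^{-1,6}_{loc}$, for which $\|\delta^*\omega_n\|_{L^6(\xi<2R)}>\kappa$. By Rellich's theorem and interior estimates, a subsequence of $\omega_n$ converges in $W^{1,6}_{loc}$. The limit is a non-zero harmonic form $\omega$ of growth $O(r^{1/2})$.

This form tends to a constant at infinity. By the maximum principle it is a combination of the $dx^i$. The orthogonality condition then gives $\omega=0$, a contradiction.
\end{proof}

\begin{thebibliography}{An2}

\bibitem[An1]{An1} M. T. Anderson, \emph{Scalar curvature, metric degenerations and the static vacuum Einstein equations on 3-manifolds, I}, Geom. Funct. Anal. 9 (1999), 855--967.

\bibitem[An2]{An2} M. T. Anderson, \emph{On the structure of solutions to the static vacuum Einstein equations}, Ann. Henri Poincar\'e 1 (2000), 995--1042.

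\bibitem[BW]{BW} R. Bach and H. Weyl, \emph{Neue L\"osungen der Einsteinschen Gravitationsgleichungen}, Math. Z. 13 (1922), 134--145.

\bibitem[Ba]{Ba} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. 39 (1986), 661--693.

\bibitem[BM]{BM} G. Bunting and A. Masood-ul-Alam, \emph{Nonexistence of multiple black holes in asymptotically Euclidean static vacuum space-time}, Gen. Rel. Grav. 19 (1987), 147--154.

\bibitem[De]{De} D. DeTurck, \emph{Existence of metrics with prescribed Ricci curvature: local theory}, Invent. Math. 65 (1981), 179--207.

\bibitem[DK]{DK} D. DeTurck and J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 249--260.

\bibitem[DC]{DC} J. S. Dowker and P. Chang, \emph{Polyhedral cosmic strings}, Phys. Rev. D 46 (1992), 3458--3464.

\bibitem[FF]{FF} V. Frolov and D. Fursaev, \emph{Black holes with polyhedral multi-string configurations}, Class. Quantum Grav. 18 (2001), 1535--1554.

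\bibitem[I]{I} W. Israel, \emph{Event horizons in static vacuum space-times}, Phys. Rev. 164 (1967), 1776--1779.

\bibitem[IK]{IK} W. Israel and K. Khan, \emph{Collinear particles and Bondi dipoles in general relativity}, Nuovo Cimento 33 (1964), 331--344.

\bibitem[JW]{JW} A. Jonsson and H. Wallin, \emph{Function Spaces on Subsets of $\R^n$}, Harwood, 1984.

\bibitem[KN]{KN} D. Korotkin and H. Nicolai, \emph{A periodic analog of the Schwarzschild solution}, arXiv:gr-qc/9403029.

\bibitem[LR]{LR} P. G. LeFloch and L. Rozoy, \emph{Existence of static axisymmetric solutions to the Einstein equations}, arXiv:2610.34555.

\bibitem[LM]{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985), 409--447.

\bibitem[Mc]{Mc} S. McCormick, \emph{Static systems with many black holes and positive cosmological constant}, arXiv:2612.13691.

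\bibitem[Mo]{Mo} F. R. Moulton, \emph{The straight line solutions of the problem of $n$ bodies}, Ann. of Math. 12 (1910), 1--17.

\bibitem[My]{My} R. C. Myers, \emph{Higher-dimensional black holes in compactified space-times}, Phys. Rev. D 35 (1987), 455--466.

\bibitem[No]{No} K. Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. 72 (1960), 105--120.

\bibitem[Oz]{Oz} T. Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem[Re]{Re} M. Reiris, \emph{A classification theorem for static vacuum black holes}, Parts I and II, Pure Appl. Math. Q. 14 (2018); Part I is arXiv:1806.00818.

\bibitem[Ro]{Ro} D. C. Robinson, \emph{A simple proof of the generalization of Israel's theorem}, Gen. Rel. Grav. 8 (1977), 695--698.

\bibitem[St]{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\end{thebibliography}

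\end{document}
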